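\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{main1}{Main Theorem 1}
\newtheorem*{main2}{Main Theorem 2}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{re}[thm]{Result}
\newtheorem{remark}[thm]{Remark}
\newenvironment{rmk}{\begin{remark} \em}{\end{remark}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{A Square Root Bound for Cyclotomic Numbers}
\author{Claude}
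\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q=ek+1$ be a power of a prime $p$. The cyclotomic numbers $(a,b)$ of order $e$
over $\F_q$ are known to be bounded when $p$ is exponentially large in $k$, while
Stepanov's method gives $(a,b)\ll k^{2/3}$ for much smaller $p$. We prove that
$(a,b)\ll k^{1/2+\eps}$ as soon as $\log\log p>(\log\log k)^{130/\eps}$. In this range
we also determine, up to a factor $k^{O(\eps)}$, the second moment of each row of
cyclotomic numbers and all additive energies of the subgroup of order $k$.
The proof uses entropy to turn an excess of additive equations into algebraic
relations in $O(\log\log k)$ variables. By a separate argument, we show that the
cyclotomic numbers are bounded already when $\log p>k^{1/2+\eps}$.
\end{abstract}

\noindent 2020 Mathematics Subject Classification 11T22 (primary), 11B30, 11G50 (secondary)

\section{Introduction and Definitions}

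Throughout, $p$ is a prime, $q=ek+1$ is a power of $p$ with $k\ge 3$, and $g$ generates
$\F_q^*$. We write $G$ for the subgroup of $\F_q^*$ of order $k$ and $C_a=g^aG$,
$0\le a\le e-1$, for its cosets.

\begin{defi}
The \textbf{cyclotomic number} $(a,b)$ is the number of $x\in C_a$ with $1+x\in C_b$.
The $m$th \textbf{additive energy} $T_m$ of $G$ is the number of solutions of
\begin{equation}\label{energy}
u_1+\dots+u_m=v_1+\dots+v_m,\qquad u_i,v_i\in G.
\end{equation}
\end{defi}

One expects the numbers $(a,b)$ to be small, and $T_m$ to be close to its trivial lower
bound $k^m$, once $p$ is moderately large in terms of $k$. The known results are of two kinds.
Those of the first kind lift equations from $\F_q$ to $\C$. Following
Betsumiya et al.\ \cite{bet}, Do Duc, Leung and Schmidt \cite{dls} proved in this way
that $(a,b)\le 3$ if $p>(\sqrt{14})^{k/\ord_k(p)}$. Over a prime field, this covers
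subgroups of order $O(\log p)$.

Results of the second kind rest on the polynomial method. For $q=p$, Garc\'ia and
Voloch \cite{gv} showed in 1988 that $(a,b)\ll k^{2/3}$ if $k\ll p^{3/4}$.
Heath-Brown and Konyagin \cite{hbk} recovered this by Stepanov's method and proved
$T_2\ll k^{5/2}$ for $k\le p^{2/3}$. After several improvements, Murphy et al.\ \cite{mrss}
reached $T_2\le k^{49/20+o(1)}$ for $k\le \sqrt p$. For large $m$, the known exponents
for $T_m$ have the shape $2m-c\log m$, see \cite{shk}. The exponent $2/3$ is the one
that corresponds to the Szemer\'edi--Trotter theorem, recently proved over arbitrary
fields by Lewko \cite{lew}. To our knowledge it has not been lowered, even under the
assumption $p>\exp(k^{\delta})$ with a small fixed $\delta>0$.

Our main result replaces $2/3$ by $1/2+\eps$ and gives essentially optimal
exponents for all energies, under a much weaker assumption.

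\begin{main1}
Let $0<\eps\le 1$ and let $m$ be a positive integer. If
$$\log\log p>(\log\log k)^{130/\eps},$$
then $T_m\ll_{\eps,m}k^{m(1+\eps)}$, and for all $a,b$ we have
$$\sum_{c=0}^{e-1}(a,c)^2\ll_\eps k^{1+2\eps}\qquad\text{and}\qquad (a,b)\ll_\eps k^{1/2+\eps}.$$
\end{main1}

Since $T_m\ge k^m$ and $\sum_c(a,c)\ge k-1$, the first two estimates are sharp apart from $\eps$.
For any fixed $A$ and large $p$, the hypothesis admits all $k\le(\log p)^A$, and even all
$k\le \exp((\log\log p)^A)$. It does not admit $k$ as large as a fixed power of $p$,
and that case remains open.

Our second result shows that an exponentially large characteristic is not needed for
cyclotomic numbers to be bounded.

\begin{main2}
For every $\eps>0$ there is a constant $C(\eps)$ such that
$$\log p>k^{1/2+\eps}\quad\text{implies}\quad (a,b)\le C(\eps)\ \text{ for all } a,b.$$
\end{main2}

The proof of Main Theorem 1 runs as follows. Suppose that some $T_m$ is too large.
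In Sections 2 and 3, we construct a random variable $Z$ such that, for an independent
copy $Z'$ and many $t\in G$, the difference $Z-tZ'$ has significantly less entropy than the pair
$(Z,Z')$. In Section 4, we show that any $O(\log\log k)$ such elements $t$ satisfy a
polynomial equation with coefficients $0,\pm1$. Thus a large part of $G$ is algebraic over
very few elements. In Section 5, we halve the number of these elements repeatedly until
none is left, and only then pass to $\C$. Section 6 combines these steps.
Main Theorem 2 is proved independently in Section 7.

\medskip

We fix some more notation. For an integer polynomial $P$, let $\|P\|$ be the sum of
the absolute values of its coefficients. A tuple over $\F_q$ satisfies a
\textbf{relation of degree less than $R$} if it is a zero of a nonzero polynomial
with coefficients in $\{0,1,-1\}$ and degree less than $R$ in each variable.
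All random variables take finitely many values. Entropy $H$, mutual information $I$
and relative entropy are taken \textbf{to the base $k$}, so that a uniformly
distributed element of $G$ has entropy $1$. The symbol $\log$ without a subscript
denotes the natural logarithm.

\section{Bounds on Entropies of Sums}

Besides the chain rule and the data processing inequality, we need two standard
facts. The second is due to Kaimanovich and Vershik \cite{kv}; see \cite{tao} for both.

\begin{re}\label{ent}
(a) If $W$ is a function of $X$ and also a function of $Y$, then
$H(X,Y)+H(W)\le H(X)+H(Y)$.

\noindent
(b) For independent random variables $Z,V$ in $\F_q$, put
$$\partial_Z(V)=H(Z+V)-H(Z)=I(V;Z+V).$$
If $Z,Z',V$ are independent, then $\partial_{Z+Z'}(V)\le\partial_Z(V)$.
\end{re}

The following quantity is a finite version of the asymptotic entropy of a random walk.

\begin{defi}
Let $\kappa_M(V)$ be the infimum of $\partial_Z(V)$ over all $Z$ that are independent of
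$V$ and take at most $k^M$ values. Let $\kappa_M(V\mid W)$ be the mean, over the values
$w$ of $W$, of $\kappa_M$ applied to the distribution of $V$ given $W=w$.
\end{defi}

Note that $\kappa_M$ is nonincreasing in $M$. By Result \ref{ent} (b), independent
copies $V_1,\dots,V_m$ of $V$ satisfy
\begin{equation}\label{upper}
H(V_1+\dots+V_m)\le M+m\,\kappa_M(V).
\end{equation}
In the other direction, if $V_1,\dots,V_m$ are independent and each takes at most
$k^b$ values, then adding them one at a time gives
\begin{equation}\label{lower}
H(V_1+\dots+V_m)\ge \kappa_{mb}(V_1)+\dots+\kappa_{mb}(V_m).
\end{equation}
The aim of this section is to extend (\ref{lower}) to weakly dependent summands.
The extension will serve as an asymmetric Balog--Szemer\'edi--Gowers theorem,
compare \cite[Theorem 2.35]{tv} and \cite{tight}.

\begin{lem}\label{plun}
Let $V$ be a function of $W$, and let $U_1,\dots,U_j$ be conditionally independent
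copies of $U$ given $W$. Then
$$H(U_1+\dots+U_j\mid W)\le H(V)+j\bigl(H(U+V)-H(V)\bigr)+j^2I(U;W).$$
\end{lem}

\begin{proof}
Fix $i\le j$ and put $R=U_1+\dots+U_{i-1}$. Result \ref{ent} (a) gives
$$H(V,U_i,R)+H(V+R+U_i)\le H(V+U_i,R)+H(U_i,V+R).$$
By conditional independence, $I(R;W)\le(i-1)I(U;W)$ and
\begin{align*}
H(V,U_i,R)&\ge H(V)+H(U_i\mid W)+H(R\mid W)\\
&\ge H(V)+H(U_i)+H(R)-iI(U;W).
\end{align*}
Hence $H(V+R+U_i)-H(V+R)\le H(U+V)-H(V)+iI(U;W)$. Now sum over $i$ and use
$H(\sum U_i\mid W)\le H(V+\sum U_i)$.
\end{proof}

\begin{lem}\label{two}
Let $V$ be a function of $W$ and suppose that $U$ and $V$ each take at most $k^b$ values.
For all positive integers $M,j$ there is $M'=M'(M,j,b)$ with
$$\kappa_{M'}(V)+\kappa_{M'}(U\mid W)\le\kappa_M(U+V)+\frac{2b}{j}+jI(U;W).$$
\end{lem}

\begin{proof}
Put $m=\lceil Mj/b\rceil$ and $M'=jmb$. Take $m$ independent copies of $(U,V,W)$. Let
$\bar U$ and $\bar V$ be the sums of the copies of $U$ and $V$, and let $\bar W$ be the tuple
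of the copies of $W$. We apply Lemma \ref{plun} to $(\bar U,\bar V,\bar W)$.
Given $\bar W$, the sum on its left-hand side has $jm$ independent terms, so that side
is at least $jm\,\kappa_{M'}(U\mid W)$ by (\ref{lower}). On the right-hand side, we have
$I(\bar U;\bar W)\le mI(U;W)$ and, by (\ref{upper}) and (\ref{lower}),
$$H(\bar U+\bar V)\le M+m\,\kappa_M(U+V),\qquad m\,\kappa_{M'}(V)\le H(\bar V)\le mb.$$
Division by $jm$ yields the assertion.
\end{proof}

\begin{prop}\label{exch}
Let $n$ be a power of $2$ and $0<\delta\le1$. There is $M=M(n,\delta)$ with the following
property. Let $u_1,\dots,u_n$ be exchangeable random variables in $\F_q$, each with
at most $k^2$ values, and put $\beta_i=H(u_i\mid u_1,\dots,u_{i-1})$.
If $\sum_i|\beta_i-\alpha|\le\delta n$ for some real $\alpha$, then
$$\sum_{i=1}^n\kappa_M(u_i\mid u_1,\dots,u_{i-1})\le H(u_1+\dots+u_n)+26\,\delta^{1/4}n.$$
\end{prop}

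\begin{proof}
By exchangeability, $2\ge\beta_1\ge\dots\ge\beta_n\ge0$. For $\ell\mid n$, cut the sequence
into consecutive blocks of length $\ell$. Let $K_\ell(M)$ be the sum, over these blocks, of
$\kappa_M$ of the sum of the block given all earlier $u_i$. We have
$K_n(1)\le H(u_1+\dots+u_n)$, and we need to bound $K_1$.

Consider the block of length $2\ell$ that follows $u_s$. Conditionally on $u_1,\dots,u_s$,
apply Lemma \ref{two} with $b=2\ell$, where $W$ is the first half of the block, $V$ is
the sum of that half and $U$ is the sum of the second half. The conditional mutual
information of the two halves equals $\sum_{i=1}^{\ell}(\beta_{s+i}-\beta_{s+\ell+i})$.
If $J_\ell$ denotes the total of these numbers over the $n/(2\ell)$ blocks, we obtain
$$K_\ell(M')\le K_{2\ell}(M)+2n/j+jJ_\ell .$$
Monotonicity of the $\beta_i$ gives $J_\ell\le2\ell$, and the hypothesis gives
$J_\ell\le\delta n$. Thus $J_\ell\le n\rho^2$ with $\rho=(2\delta\ell/n)^{1/4}\le1$.
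For $j=\lceil1/\rho\rceil$, the last two terms add up to at most $4n\rho$. Summing over
$\ell=n/2,n/4,\dots,1$, we get a total error of at most
$4\delta^{1/4}n/(1-2^{-1/4})<26\,\delta^{1/4}n$.
\end{proof}

\section{Subgroups with Large Additive Energy}

In this section, we consider a sequence of pairs $(q,k)$ with $k\to\infty$ along which
$\tau(m)=\lim\log_kT_m$ exists for every $m$. Assertions are made for all sufficiently
late members of the sequence, and constants do not depend on the member.

We have $T_m=q^{-1}\sum_\chi|\sum_{u\in G}\chi(u)|^{2m}$, where $\chi$ runs through the
additive characters of $\F_q$. Hence $\tau$ is convex. Moreover, $\tau(0)=0$, $\tau(1)=1$
and $\tau(m)\le2m$. It follows that $\Theta=\lim\tau(m)/m$ exists, that $1\le\Theta\le2$, and that
\begin{equation}\label{convex}
\tau(m)\le1+(m-1)\Theta\le m\Theta\qquad(m\ge1).
\end{equation}

The next two lemmas are modelled on a union of cosets of an additive subgroup, an example
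familiar from the work of Bateman and Katz \cite{bk}. Over $\F_2$, Cohen \cite{coh}
extracts an actual subgroup from a power saving in the size of a sumset, using the
theorem of Gowers, Green, Manners and Tao \cite{ggmt}. For us, a small value of
$\kappa_M$ is an adequate substitute for a subgroup.

\begin{lem}\label{first}
For every $\eta>0$ there is a constant $M$ such that some random variable $B$ in $G$ satisfies
$2H(B)-\kappa_M(B)\ge\Theta-\eta$.
\end{lem}

\begin{proof}
Let $\delta$ be a small negative power of $2$. Fix a power $N$ of $2$ with
$\delta^{1/\delta}N\ge1$ and $2\Theta N-2\tau(N)<\delta^{1/\delta}N$. Choose a solution of
(\ref{energy}) with $m=N$ uniformly at random. Then $u_1,\dots,u_N$ are exchangeable, and
the numbers $\beta_i$ of Proposition \ref{exch} form a nonincreasing sequence in $[0,1]$.
So one of the values $n=\delta^iN$, $0\le i<1/\delta$, satisfies
$\beta_{\delta n}-\beta_n\le\delta$. This implies $\sum_{i\le n}|\beta_i-\beta_n|\le2\delta n$.

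Put $\mathbf u=(u_1,\dots,u_n)$ and $S=u_1+\dots+u_n$, and let $R$ consist of the other
$2N-n$ coordinates of the solution. Both $\mathbf u$ and $R$ determine $S$, so
$$\log_kT_N\le H(\mathbf u)+H(R)-H(S).$$
Two conditionally independent copies of $R$ given $S$ form, after reordering, a solution of
(\ref{energy}) with $m=2N-n$. Hence $2H(R)-H(S)\le\log_kT_{2N-n}$. With (\ref{convex}) and
the choice of $N$, we conclude that
$$2H(\mathbf u)-H(S)\ge2\log_kT_N-\log_kT_{2N-n}\ge(\Theta-\delta)n.$$
Proposition \ref{exch} now provides a constant $M$ with
$$\frac1n\sum_{i=1}^n\bigl(2\beta_i-\kappa_M(u_i\mid u_1,\dots,u_{i-1})\bigr)
\ge\Theta-\delta-26(2\delta)^{1/4}\ge\Theta-\eta.$$
Take for $B$ a suitable $u_i$, conditioned on suitable values of its predecessors.
\end{proof}

\begin{lem}\label{second}
For every $0<\eta<1$ there is a constant $M$ such that some random pair $(u,u')$ in
$G\times G$ satisfies
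$$H(u,u')\ge\Theta-\eta\qquad\text{and}\qquad\kappa_M(u-u')<\eta^2.$$
\end{lem}

\begin{proof}
Put $\lambda=\eta^2/31$ and $\delta=\lambda^8$. By Lemma \ref{first}, there are $B$ and $M_0$
with $2H(B)-\kappa_{M_0}(B)\ge\Theta-\delta$. Let $S_m$ be a sum of $m$ independent copies of
$B$. The increments $d_m=H(S_{m+1})-H(S_m)$ lie in $[0,1]$ and are nonincreasing by
Result \ref{ent} (b). For $r=\lceil M_0/\delta\rceil$, inequality (\ref{upper}) gives
$$d_{r-1}\le H(S_r)/r\le\kappa_{M_0}(B)+\delta.$$
By the pigeonhole principle, there is $m\ge1$, bounded in terms of $r$ and $\delta$, with
$d_m-d_{r(m+1)}\le\delta/r$.

\medskip\noindent
\textbf{Step 1.} Take copies $B_1,\dots,B_r$ of $B$ and $Z_1,\dots,Z_r$ of $S_m$, all
independent. Put $W=\sum B_i$, $Y_i=B_i+Z_i$ and $\mathbf Y=(Y_1,\dots,Y_r)$. Then
$I(B_1,\dots,B_r;\mathbf Y)=rd_m$, whereas
$$I(W;\mathbf Y)\ge I(W;Y_1+\dots+Y_r)=H(S_{rm+r})-H(S_{rm})\ge rd_{r(m+1)}.$$
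Subtracting, we find $I(B_1,\dots,B_r;\mathbf Y\mid W)\le\delta$. Writing
$(u,Z,Y)=(B_1,Z_1,Y_1)$, we therefore have
\begin{equation}\label{hidden}
H(u\mid W,Y)\ge H(u\mid W)-\delta=H(B)-d_{r-1}-\delta.
\end{equation}
Let $(u',Z')$ be a conditionally independent copy of $(u,Z)$ given $(W,Y)$, and put
$D=u-u'=Z'-Z$. By (\ref{hidden}),
$$H(u,u')\ge H(u)+H(u'\mid W,Y)\ge\Theta-3\delta.$$
Since $Z$ is independent of $(u,W)$, inequality (\ref{hidden}) also gives
$$I(Z;D)\le I(Z;u'\mid u,W)\le H(u'\mid W)-H(u'\mid W,Y)\le\delta.$$

\noindent
\textbf{Step 2.} Let $n$ be the least power of $2$ with $n\ge2m/\delta$. As $Z$ and $Z'$ have
the same distribution, there is a Markov chain with $n$ steps in which each pair of consecutive
states is distributed as $(Z,Z')$. Its increments are distributed as $D$, their joint entropy
is at least $nH(D\mid Z)\ge n(H(D)-\delta)$, and their sum has entropy at most
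$2H(Z)\le\delta n$. These three properties persist if we permute the increments uniformly at
random. Proposition \ref{exch}, with $\alpha=H(D)$, applies to the resulting exchangeable
sequence $D_1,\dots,D_n$.

Choose $i$ uniformly from $\{1,\dots,n\}$, identify $D_i$ with $D$, and put
$W'=(i,D_1,\dots,D_{i-1})$. For a suitable constant $M$, we then have
$$I(D;W')\le\delta,\qquad\kappa_M(D\mid W')\le\delta+26\,\delta^{1/4}\le27\lambda^2.$$
Couple $(u,u')$ and $W'$ so that they are conditionally independent given $D$. Then
$H(u,u'\mid W')\ge\Theta-4\delta$. Hence, after conditioning on some value of $W'$,
$$H(u,u')-\kappa_M(D)/\lambda\ge\Theta-31\lambda\ge0.$$
As $H(u,u')\le2$, this forces $\kappa_M(D)\le2\lambda$, and the lemma follows.
\end{proof}

The multiplicative structure of $G$ now enters for the first time.

\begin{thm}\label{dilates}
Suppose that $\Theta\ge1+\eps$ with $\eps>0$. Then there are a constant $M$, a random variable
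$Z$ with at most $k^M$ values, and a set $\cT\subset G$ with $|\cT|\ge k^{\eps/3}$, such that
$$H(Z-tZ')\le2H(Z)-\eps/3\qquad\text{for all }t\in\cT,$$
where $Z'$ is an independent copy of $Z$.
\end{thm}

\begin{proof}
Apply Lemma \ref{second} with $\eta=\eps/20$, put $D=u-u'$, and choose $Z$ with at most $k^M$
values and $\partial_Z(D)\le\eta^2$. For $d\in\F_q$, let $\phi(d)\in[0,\infty]$ be the relative
entropy of the distribution of $Z+d$ with respect to that of $Z+D$. For every $\xi$ independent
of $Z$, we have $\partial_Z(\xi)\le\mathbb E\,\phi(\xi)$, with equality for $\xi=D$.
Put $\cE=\{d:\phi(d)\le\eta\}$. Then
\begin{equation}\label{absorb}
\partial_Z(\xi)\le\eta\quad\text{whenever $\xi$ takes its values in }\cE,
\end{equation}
and $D\notin\cE$ has probability at most $\eta$. If $P$ is the number of pairs in $G\times G$
with difference in $\cE$, it follows that $H(u,u')\le\log_k(2P)+2\eta$. Thus
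$P\ge k^{\Theta-3\eta}/2$.

All elements of $C_c$ have the same number $r_c$ of representations as a difference of two
elements of $G$. We have $\sum r_c=k-1$ and, by (\ref{convex}),
$\sum r_c^2\le T_2/k\le k^{\Theta+\eta}$. Put $n_c=|\cE\cap C_c|$ and call $c$ rich if
$n_c\ge k^{\eps/2}$. The difference $0$ and the cosets that are not rich contribute at most
$2k^{1+\eps/2}$ to $P$. So the sum of $r_cn_c$ over the rich $c$ is at least
$k^{\Theta-4\eta}$, and the Cauchy--Schwarz inequality yields
$$Q:=\sum_{c\text{ rich}}n_c^2\ge k^{\Theta-9\eta}\ge2k^{1+\eps/2}.$$
Let $\cE'$ be the part of $\cE$ in the rich cosets. Then $Q=\sum_{t\in G}|\cE'\cap t\cE'|$.
Let $\cT$ be the set of those $t$ whose term is at least $k^{\eps/2}$. The other terms add up
to at most $Q/2$, and no term exceeds $|\cE'|\le k^{-\eps/2}Q$. Therefore
$|\cT|\ge k^{\eps/2}/2\ge k^{\eps/3}$.

For $t\in\cT$, let $\xi$ be uniform on $\cE\cap t\cE$ and independent of $(Z,Z')$.
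Applying (\ref{absorb}) to $\xi$ and to $\xi/t$, we get
$$H(Z-tZ')+H(\xi)\le H(Z+\xi,\,tZ'+\xi)\le2H(Z)+2\eta.$$
Since $H(\xi)\ge\eps/2$, the proof is complete.
\end{proof}

\section{Relations with Small Coefficients}

We now convert the loss of entropy in Theorem \ref{dilates} into exact equations.
The change of variables in the proof is Ar\i kan's polar transform \cite{ari}, with a
different multiplier at each level.

\begin{thm}\label{relation}
Let $M\ge1$ and $0<\gamma\le1$. For every large $k$ there is a positive integer
$n\ll_{M,\gamma}\log\log k$ with the following property. Let $Z,Z'$ be independent and
identically distributed in $\F_q$, with at most $k^M$ values. If $t_1,\dots,t_n\in\F_q$ and
$$H(Z+t_iZ')\le2H(Z)-\gamma\qquad(1\le i\le n),$$
then $(t_1,\dots,t_n)$ satisfies a relation of degree less than $2$.
\end{thm}

\begin{proof}
Let $m$ be the least integer with $2^m>16M^2\gamma^{-1}\log_2k$, and put
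$n=\lceil8^{4M/\gamma}\rceil m$ and $j=\gamma m/(4M)$. Write $[n]=\{1,\dots,n\}$ and
$t^E=\prod_{i\in E}t_i$ for $E\subset[n]$. Assume that there is no relation. This means that
distinct subfamilies of $(t^E)_{E\subset[n]}$ have distinct sums.

Order the subsets of $[n]$ totally by declaring $S'\prec S$ if the least element of their
symmetric difference lies in $S$. Let $X_E$, $E\subset[n]$, be independent copies of $Z$.
For $S\subset A\subset[n]$, define
$$Y^A_S=\sum_{S\subset E\subset A}t^{E\setminus S}X_E,\qquad
\mu_A(S)=H\bigl(Y^A_S\bigm|Y^A_{S'}:S'\subset A,\ S'\prec S\bigr).$$
The map from $(X_E)_{E\subset A}$ to $(Y^A_S)_{S\subset A}$ is unitriangular. Hence
\begin{equation}\label{mass}
\sum_{S\subset A}\mu_A(S)=2^{|A|}H(Z)\le2^{|A|}M.
\end{equation}

\noindent
\textbf{Claim 1.} Every $A$ with $|A|=m$ has a subset $S$ with $|S|\ge j$ and
$\mu_A(S)\ge\gamma/4$.

\smallskip
Let $i\in A$. The $Y^A_S$ with $i\notin S$ are functions of the $2^{m-1}$ variables
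$X_E+t_iX_{E\cup\{i\}}$, $E\subset A\setminus\{i\}$. By the chain rule,
$\sum_{S\not\ni i}\mu_A(S)\le2^{m-1}(2H(Z)-\gamma)$. Subtracting this from (\ref{mass})
and summing over $i$, we get $\sum_S|S|\mu_A(S)\ge2^{m-1}\gamma m$. The sets with $|S|<j$
contribute at most $2^mMj=2^{m-2}\gamma m$. Hence $\sum_{|S|\ge j}\mu_A(S)\ge2^{m-2}\gamma$,
which proves Claim 1.

\medskip\noindent
\textbf{Claim 2.} For $A$ and $S$ as in Claim 1, we have
$\mu_{[n]}(S)\ge\dfrac{2^{n-2m}\gamma}{16M\log_2k}$.

\smallskip
Let $E$ run through the subsets of $[n]\setminus A$. Apply the transform belonging to $A$ to the
family $(X_{E'\cup E})_{E'\subset A}$. Let $V_E$ be the output with index $S$, and $W_E$ the
tuple of earlier outputs. The pairs $(V_E,W_E)$ are independent and identically distributed, and
$$H(V_E\mid W_E)=\mu_A(S),\qquad Y^{[n]}_S=\sum_Et^EV_E.$$
If $S'\subset[n]$ and $S'\prec S$, then $S'\cap A\prec S$. So $Y^{[n]}_{S'}$ is a function of
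the $W_E$.

Independently for each $E$, take a conditionally independent copy $V'_E$ of $V_E$ given $W_E$,
and form the set $\Pi_E=\{V_E,V'_E\}$. Let $\pi$ be the probability that $|\Pi_E|=2$. As $V_E$
takes at most $k^{2^mM}$ values, Fano's inequality gives
$$\gamma/4\le H(V_E\mid W_E,V'_E)\le\log_k2+2^mM\pi.$$
Thus $\pi\ge2^{-m}\gamma/(8M)$ for large $k$. Given all $W_E$ and $\Pi_E$, the $V_E$ are
independent and uniform on the sets $\Pi_E$.

Let $\Pi$ be one more independent copy of these random sets, and regard all the sets as fixed
for the moment. Take independent variables $U_E$ uniform on $\Pi_E$ and $U^*_E$ uniform on
$\Pi$. Put $\Sigma=\sum_Et^EU_E$ and $\Sigma_E=\sum_{E'\prec E}t^{E'}U_{E'}$.
By Result \ref{ent} (b),
$$H\Bigl(\sum_Et^EU^*_E\Bigr)\le H\Bigl(\Sigma+\sum_Et^EU^*_E\Bigr)
\le H(\Sigma)+\sum_E\partial_{\Sigma_E}(t^EU^*_E).$$
Now average over the sets. The mean of $\partial_{\Sigma_E}(t^EU^*_E)$ equals that of
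$\partial_{\Sigma_E}(t^EU_E)$, and the latter numbers add up to $H(\Sigma)$. Since conditioning
does not increase entropy, the mean of $H(\Sigma)$ is at most $\mu_{[n]}(S)$. If $|\Pi|=2$, then
the left-hand side equals $2^{n-m}\log_k2$, because there is no relation. We obtain
$2^{n-m}\pi\log_k2\le2\mu_{[n]}(S)$, which proves Claim 2.

\medskip
A set with at least $j$ elements lies in a proportion at most $(m/n)^j\le8^{-m}$ of the
$m$-element subsets of $[n]$. Therefore Claim 1 produces at least $8^m$ distinct sets $S$.
By Claim 2 and (\ref{mass}),
$$2^nM\ge8^m\cdot\frac{2^{n-2m}\gamma}{16M\log_2k},$$
contrary to the choice of $m$.
\end{proof}

\section{Descent to Equations over {\boldmath$\C$}}

So far, the characteristic has played no role. In this section, we show that for large $p$
only a small part of $G$ can be algebraic, of low complexity, over a short tuple.

\begin{defi}
Let $\x\in\F_q^n$, where $n\ge0$, and let $D\ge2$ be an integer. We denote by $G_\x(D)$ the set of
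those $t\in G$ for which there is $P\in\Z[\X,Y]$, $\X=(X_1,\dots,X_n)$, such that
\begin{itemize}
\item[(i)] $P(\x,Y)$ is a nonzero polynomial over $\F_q$ with the root $t$,
\item[(ii)] $P$ has total degree at most $D$ in $\X$, degree at most $D$ in $Y$, and
$\|P\|\le2^D$.
\end{itemize}
\end{defi}

By deleting terms of $P$, we may always assume that its leading coefficient with respect to
$Y$ does not vanish at $\x$.

\begin{lem}\label{closure}
If $s,t\in G_\x(D)$ and $L\ge1$, then $t^{-1}\in G_\x(D)$, $st\in G_\x(D^3)$ and
$t^L\in G_\x(2LD)$.
\end{lem}

\begin{proof}
Let $P$ and $Q$ be polynomials for $t$ and $s$, of degrees $d$ and $d'$ in $Y$. We use
\begin{gather*}
Y^dP(\X,1/Y),\qquad\Res_U\bigl(P(\X,U),U^{d'}Q(\X,Y/U)\bigr),\\
\Res_U\bigl(P(\X,U),Y-U^L\bigr),
\end{gather*}
respectively, where $U^{d'}Q(\X,Y/U)$ is given the formal degree $d'$ in $U$. The leading
coefficients in $Y$ of both resultants are products of powers of those of $P$ and $Q$,
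so (i) holds. The degree and the norm of a Sylvester determinant are bounded by the sum of
the degrees and the product of the norms of its rows. This gives (ii) with $2D^2\le D^3$ and
$2LD$ in place of $D$.
\end{proof}

\begin{lem}\label{base}
Let $\Omega\subset G$ and $R\ge2$. If every tuple in $\Omega^b$ satisfies a relation of degree
less than $R$, then $\Omega\subset G_\x(bR)$ for some tuple $\x$ of length less than $b$.
\end{lem}

\begin{proof}
Let $\x$ be a longest tuple over $\Omega$, possibly empty, that satisfies no such relation.
For $t\in\Omega$, the tuple $(\x,t)$ satisfies a relation $P$. By the choice of $\x$, no nonzero
coefficient of a power of $Y$ in $P$ vanishes at $\x$. Finally, $\|P\|\le R^b\le2^{bR}$.
\end{proof}

In the next three lemmas, $\x$ has length $n$, we assume $D\ge n+8$, and we put
$$L=D^{50},\qquad\Delta=D^9,\qquad
\Omega=\{\omega\in G:\ \omega,\ \omega^L,\ \omega^{L^2}\in G_\x(\Delta)\}.$$

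\begin{lem}\label{cover}
If $|G_\x(D^{306})|\le K|G_\x(D)|$, then $|\Omega|\ge|G_\x(D)|/K^2$.
\end{lem}

\begin{proof}
We use Ruzsa's covering argument. Put $A=G_\x(D)$ and $B=\{t^L,t^{L^2}:t\in A\}$.
By Lemma \ref{closure}, we have $B\subset G_\x(D^{102})$ and $BA\subset G_\x(D^{306})$.
So a maximal family of disjoint sets $yA$ with $y\in B$ has at most $K$ members, and the
corresponding sets $yAA^{-1}$ cover $B$. Hence there are $y,y'$ and at least $|A|/K^2$ elements
$t\in A$ with $t^L\in yAA^{-1}$ and $t^{L^2}\in y'AA^{-1}$. Fix one of them, say $t_0$.
As $AA^{-1}AA^{-1}\subset G_\x(D^9)$, all quotients $t/t_0$ lie in $\Omega$.
\end{proof}

\begin{lem}\label{halve}
There is a tuple $\x'$ of length at most $n/2$ with $\Omega\subset G_{\x'}(D^{151})$.
\end{lem}

\begin{proof}
Put $b=\lfloor n/2\rfloor+1$. By Lemma \ref{base}, it is enough to find a relation of degree
less than $L^3$ for arbitrary $\omega_1,\dots,\omega_b\in\Omega$. List the elements
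$\omega_l,\omega_l^L,\omega_l^{L^2}$ as $y_1,\dots,y_{3b}$. The $L^{3b}$ monomials of degree
less than $L^3$ in each $\omega_l$ are the products $\prod y_i^{f_i}$ with $0\le f_i<L$.

Let $P_i$ be a polynomial for $y_i$, with leading coefficient $a_i(\X)$ in $Y$. Pseudo-division
shows that, for $0\le f<L$, the polynomial $a_i^LY^f$ is congruent modulo $P_i$ to an integer
polynomial of degree less than $\Delta$ in $Y$, degree at most $L\Delta$ in $\X$, and norm at most
$\|P_i\|^L$. Multiplying these, we get
$$\prod_ia_i(\x)^L\cdot\prod_iy_i^{f_i}=R_{\mathbf f}(\x,y_1,\dots,y_{3b}),$$
where the integer polynomial $R_{\mathbf f}$ has degree at most $3bL\Delta$ in $\X$, degree less
than $\Delta$ in each other variable, and norm at most $2^{3bL\Delta}$.

The $R_{\mathbf f}$ together involve at most $(8bL\Delta)^n\Delta^{3b}$ monomials. In the sum of
a subfamily of the $R_{\mathbf f}$, there are at most $2^{8bL\Delta}$ possibilities for each
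coefficient. Since $n+1\le2b$, the binary logarithm of the number of such sums is at most
$$(8bL\Delta)^{2b}\Delta^{3b}=(64b^2D^{45}L^2)^b<L^{3b}.$$
So two distinct subfamilies have the same sum. As $\prod a_i(\x)\ne0$, their difference is the
required relation.
\end{proof}

For the last step, we need the theorem of Blanksby and Montgomery \cite{bm}. Let $\cM$ denote
the Mahler measure and $h$ the absolute logarithmic Weil height.

\begin{re}\label{lehmer}
Let $P\in\Z[Y]$ be irreducible of degree $d\ge1$, with $P(0)\ne0$. If
$\cM(P)\le1+1/(52d\log6d)$, then $\pm P$ is a cyclotomic polynomial.
\end{re}

\begin{lem}\label{end}
If $n=0$ and $\log p>D^{69}$, then $|\Omega|\le D^{37}$.
\end{lem}

\begin{proof}
Let $\omega\in\Omega$. The polynomial for $\omega$ has an irreducible factor $P\in\Z[Y]$ of
positive degree with $P(\omega)=0$, and we have $\deg P\le\Delta$ and $\cM(P)\le2^\Delta$.
Let $Q$ be the polynomial for $\omega^L$. The resultant of $P(Y)$ and $Q(Y^L)$ is divisible by
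$p$. Its absolute value is at most $\cM(P)^{L\Delta}\|Q\|^\Delta<p$, so it is zero.
Hence $Q(\alpha^L)=0$ for a complex root $\alpha$ of $P$, and
$$\log\cM(P)\le\Delta\,h(\alpha)=\frac{\Delta}{L}\,h(\alpha^L)
\le\frac{\Delta}{L}\log\cM(Q)\le D^{-32}.$$
By Result \ref{lehmer}, $\pm P$ is the $\nu$th cyclotomic polynomial for some $\nu$.
From $\varphi(\nu)\le\Delta$ we get $\nu\le2\Delta^2$. Thus $\omega$ has order at most
$2\Delta^2$, and $G$ contains at most $4\Delta^4\le D^{37}$ such elements.
\end{proof}

\begin{thm}\label{descent}
Let $0<\gamma\le1$ and $n\ge8$. If $|G_\x(2n)|\ge k^\gamma$ for a tuple $\x$ of length at
most $n$, then
$$\min\{\log\log p,\ \gamma\log k\}\le74\,(4n)^{43/\gamma}.$$
\end{thm}

\begin{proof}
Put $r=\lfloor\log_2n\rfloor+2$ and $K=k^{\gamma/(4r)}$. Starting with $D=2n$, we repeatedly
modify the pair $(\x,D)$.

\medskip\noindent
\textbf{Case 1.} $|G_\x(D^{306})|>K|G_\x(D)|$. We replace $D$ by $D^{306}$ and keep $\x$.

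\medskip\noindent
\textbf{Case 2.} $|G_\x(D^{306})|\le K|G_\x(D)|$. Then $|\Omega|\ge|G_\x(D)|/K^2$ by
Lemma \ref{cover}. If $\x$ is empty, we stop. Otherwise we replace $(\x,D)$ by $(\x',D^{306})$,
with $\x'$ from Lemma \ref{halve}.

\medskip
The length of $\x$ is at least halved in Case 2, so this case occurs at most $r$ times.
Altogether it costs a factor of at most $K^{2r}=k^{\gamma/2}$. Each occurrence of Case 1 gains a
factor $K$, and $|G|=k$, so Case 1 occurs at most $4r/\gamma$ times. The process therefore stops,
with $\x$ empty, $|\Omega|\ge k^{\gamma/2}$ and
$$\log D\le306^{5r/\gamma}\log(2n)\le(4n)^{43/\gamma}.$$
By Lemma \ref{end}, we have $\log p\le D^{69}$ or $k^{\gamma/2}\le D^{37}$.
\end{proof}

\section{The Square Root Bound}

We restate our first main result and assemble its proof.

\begin{main1}
Let $0<\eps\le 1$ and let $m$ be a positive integer. If
\begin{equation}\label{hyp}
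\log\log p>(\log\log k)^{130/\eps},
\end{equation}
then $T_m\ll_{\eps,m}k^{m(1+\eps)}$, and for all $a,b$ we have
$$\sum_{c=0}^{e-1}(a,c)^2\ll_\eps k^{1+2\eps}\qquad\text{and}\qquad (a,b)\ll_\eps k^{1/2+\eps}.$$
\end{main1}

\begin{proof}
Suppose that $T_m/k^{m(1+\eps)}\to\infty$ along a sequence of pairs $(q,k)$ satisfying
(\ref{hyp}). Then $k\to\infty$, since $T_m\le k^{2m}$. A diagonal argument yields a subsequence
as in Section 3, and (\ref{convex}) shows that $\Theta\ge1+\eps$.

Put $\gamma=\eps/3$ and take $\cT$ from Theorem \ref{dilates}. The existence of a relation is
not affected by changing signs. So Theorem \ref{relation} gives an integer $n$ with
$8\le n\ll\log\log k$ such that every tuple in $\cT^n$ satisfies a relation of degree less
than $2$. By Lemma \ref{base}, we have $\cT\subset G_\x(2n)$ for some $\x$ of length less than
$n$. Theorem \ref{descent} now yields
$$\min\{\log\log p,\ \gamma\log k\}\ll(\log\log k)^{129/\eps},$$
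which contradicts (\ref{hyp}) for large $k$. This proves the bound on $T_m$.

Each element of $C_c$ has exactly $(a,c)$ representations $u+x$ with $u\in G$ and $x\in C_a$.
Hence $k\sum_c(a,c)^2$ is at most the number of solutions of $u-u'=x'-x$ with $u,u'\in G$ and
$x,x'\in C_a$. By the Cauchy--Schwarz inequality, this number is at most $T_2$. The remaining
assertions thus follow from the case $m=2$.
\end{proof}

As an application, almost all Gauss periods show square root cancellation.

\begin{cor}
Assume (\ref{hyp}) and let $\chi$ be a nontrivial additive character of $\F_q$. For every $A>0$,
we have
$$\Bigl|\sum_{x\in C_a}\chi(x)\Bigr|\le k^{1/2+\eps}$$
for all but $O_{\eps,A}(ek^{-A})$ values of $a$.
\end{cor}

\begin{proof}
The sum over $a$ of the $2m$th powers of the left-hand side is at most $qT_m/k\le2eT_m$.
So there are $O_{\eps,m}(ek^{-m\eps})$ exceptions. Take $m\ge A/\eps$.
\end{proof}

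\begin{rmk}
The exponent $1/2$ arises in the proof of Theorem \ref{dilates}, where $Q$ has to exceed the
number $k$ of available dilates. The restriction on $p$ arises only in Section 5.
\end{rmk}

\section{The Case {\boldmath$\log p>k^{1/2+\eps}$}}

In this range, we can lift many solutions of $1+x=y$ to characteristic zero at once.
We recall the statement to be proved.

\begin{main2}
For every $\eps>0$ there is a constant $C(\eps)$ such that
$$\log p>k^{1/2+\eps}\quad\text{implies}\quad (a,b)\le C(\eps)\ \text{ for all } a,b.$$
\end{main2}

Orders of single points on curves over finite fields were studied by Voloch \cite{vol}, and in
large characteristic by Barroero et al.\ \cite{bar} and Campagna and Dill \cite{cd}. The last
paper treats multiplicative relations by arithmetic intersection theory, as we do. Our saving
comes from working on a high power of the line $y=1+x$, where on average only every second
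relation can lower the dimension. We need a theorem of Beukers and Schlickewei \cite{bs} and
the arithmetic B\'ezout inequality, see \cite[Section 3.2]{bgs}.

\begin{re}\label{unit}
A subgroup of $(\C^*)^2$ of rank $\rho$ contains at most $2^{8\rho+8}$ solutions of $x+y=1$.
\end{re}

\begin{re}\label{bezout}
For an integral closed subscheme $V$ of $\mathbb P^n_\Z$, let $\hgt V\ge0$ be its Faltings height
for the Fubini--Study metric, and let $\deg V$ be the degree of its generic fibre.
If $V$ lies in the fibre over $p$, then $\deg V=0$ and $\hgt V\ge\log p$.
If $V$ is flat over $\Z$ and $F$ is an integral form of degree $d\ge1$ that does not vanish on
$V$, then every irreducible component $V'$ of $V\cap\{F=0\}$ satisfies
$$\deg V'\le d\deg V,\qquad\hgt V'\le d\hgt V+\deg V\cdot\log\|F\|.$$
\end{re}

\begin{proof}[Proof of Main Theorem 2]
Fix an integer $r\ge2$ with $2/(r-1)<\eps$ and put $n=2^{16r+9}$. We show that $(a,b)\ge n$ implies
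\begin{equation}\label{goal}
\log p\ll_rk^{1/2+2/(r-1)}.
\end{equation}
This suffices, since (\ref{goal}) and $\log p>k^{1/2+\eps}$ bound $k$, and $(a,b)\le k$.

Let $x_1,\dots,x_n\in C_a$ be distinct, with $1+x_i\in C_b$. The vectors
$(\mathbf u,\mathbf v)\in\Z^{2n}$ with $\sum u_i=\sum v_i=0$ form a lattice of rank $2n-2$.
Those with $\prod x_i^{u_i}(1+x_i)^{v_i}=1$ form a sublattice of index at most $k$.
By Minkowski's second theorem, this sublattice contains linearly independent vectors whose
$\ell^1$-norms satisfy
\begin{equation}\label{mink}
2\le\lambda_1\le\dots\le\lambda_{2n-2},\qquad\lambda_1\cdots\lambda_{2n-2}\ll_rk.
\end{equation}
For the $j$th vector, clear the denominators in $\prod X_i^{u_i}(X_0+X_i)^{v_i}-1$.
This gives a form $F_j$ of degree $\lambda_j/2$ with $\|F_j\|\le2^{\lambda_j}$. It vanishes at
the closed point $z$ of $\mathbb P^n_\Z$ determined by $(1:x_1:\dots:x_n)$.

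Put $V_0=\mathbb P^n_\Z$, and define $V_j$ as follows for as long as $V_{j-1}$ is flat over $\Z$.
If $F_j$ vanishes on $V_{j-1}$, let $V_j=V_{j-1}$. Otherwise, call $j$ a \emph{cut} and let $V_j$
be an irreducible component of $V_{j-1}\cap\{F_j=0\}$ that contains $z$.

Suppose that $V_j$ is flat and that $s$ of the indices $1,\dots,j$ are cuts. The function field of
$V_j$ has transcendence degree $n-s$ over $\Q$ and embeds into $\C$. It is generated by the
functions $\xi_i=X_i/X_0$. Their values at $z$ show that they are distinct and differ from $0$
and $-1$. The group $\Gamma$ generated by $-1$ and all $\xi_i$ and $1+\xi_i$ has rank at most
$2n-j$. It has rank at least $2(n-s)$, because $n-s$ of the $\xi_i$ are algebraically independent.
Moreover, $\Gamma^2$ contains the $n$ solutions $(1+\xi_i,-\xi_i)$ of $x+y=1$, so $\Gamma$ has
rank greater than $r$ by Result \ref{unit}. Thus
\begin{equation}\label{cuts}
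j\le2s\qquad\text{and}\qquad j<2n-r.
\end{equation}

Consequently, the construction ends at some $J\le2n-r$, with $V_J$ in the fibre over $p$.
Let $j_1<\dots<j_s=J$ be all the cuts. We have $s\le n+1$, and (\ref{cuts}) applied to
$V_{j_i-1}$ gives $j_i\le2i-1$. By Result \ref{bezout}, a cut $j$ multiplies $\hgt+\deg$ by at
most $2\lambda_j$. Hence
$$\log p\ll_r\lambda_{j_1}\cdots\lambda_{j_s}
\le\lambda_1\lambda_3\cdots\lambda_{2n-3}\cdot\lambda_J^2.$$
Finally, (\ref{mink}) implies $\lambda_1\lambda_3\cdots\lambda_{2n-3}\ll_rk^{1/2}$ and
$\lambda_J^{r-1}\ll_rk$. This proves (\ref{goal}).
\end{proof}

\begin{rmk}
Main Theorem 2 does not contain the result of \cite{dls}. The latter gives the explicit
bound $3$, and its hypothesis becomes weaker as $\ord_k(p)$ grows. Over prime fields, however,
the range in which cyclotomic numbers are known to be bounded is extended from $k\ll\log p$
to $k\le(\log p)^{2-\eps}$.
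\end{rmk}

\end{document}
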